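\documentclass[11pt]{amsart}
\usepackage[margin=1in,letterpaper]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}

\newcommand\define[1]{\emph{#1}}
\newcommand\bZ{\mathbb Z}
\newcommand\bR{\mathbb R}
\newcommand\bH{\mathbb H}
\newcommand\bK{\mathbb K}
\newcommand\cT{\mathcal T}
\newcommand\cI{\mathcal I}
\newcommand\D{\mathrm D}

\title{Realizing cycles by hyperbolic manifolds of nearly linear volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Thom, every integral homology class has a positive multiple that is the image of the fundamental class of a closed oriented manifold. We ask whether the manifold can be chosen hyperbolic, and how large it must be in comparison with a cycle representing the class.

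In every dimension $n\geq 2$, the finite covers of a single closed hyperbolic manifold suffice; any closed arithmetic manifold of simplest type will do. In particular, every closed oriented manifold receives a map of non-zero degree from a closed hyperbolic manifold. This proves a conjecture of Kotschick and L\"oh, which was known for $n\leq 4$. The multiple can moreover be chosen independently of the space and the class, and a cycle with $V$ simplices then requires a cover with only $O(V\log^n V)$ sheets. This is optimal up to the logarithmic factor. The main step builds a finite cover of a hyperbolic manifold with corners face by face, following a shelling of a sphere backwards.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction: Which manifolds are needed in Steenrod's problem?}

Let $X$ be a topological space and let $z\in H_n(X;\bZ)$. A closed oriented $n$-manifold $M$ \define{realizes} $z$ if $f_*[M]=z$ for some continuous map $f:M\to X$. Steenrod asked which classes can be realized. Thom~\cite{Thom} showed that some cannot, but that every class has a positive multiple that can. When $X$ is itself a closed connected oriented $n$-manifold, a connected manifold realizing a non-zero multiple of $[X]$ is said to \define{dominate} $X$.

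Thom obtains $M$ from transversality and a finiteness theorem in homotopy theory, which give little information about it. Two questions remain:
\begin{enumerate}
\item\label{q1} How special can the geometry of $M$ be?
\item\label{q2} How large must $M$ and the multiple be, in terms of a cycle representing $z$?
\end{enumerate}

For question~(\ref{q1}), hyperbolization procedures show that $M$ can be taken aspherical, and even negatively curved with arbitrarily tight pinching \cite{DJ,CD,Ontaneda}. Kotschick and L\"oh~\cite{KL} conjectured that constant curvature is enough: every closed connected oriented manifold of dimension at least two should be dominated by a closed hyperbolic manifold. We will find such manifolds in the following familiar family.

\begin{definition}\label{def.simplest}
Let $\bK\subset\bR$ be a totally real number field with ring of integers $\mathcal O$. Let $q$ be a quadratic form over $\bK$ of signature $(n,1)$ that is positive definite at every other real place of $\bK$. A hyperbolic $n$-manifold is \define{arithmetic of simplest type} if its fundamental group is, up to conjugacy, commensurable with the group of isometries of $\bH^n$ given by $\mathrm O(q,\mathcal O)$ for some such $q$.
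\end{definition}

The form $x_1^2+\dots+x_n^2-\sqrt2\,x_0^2$ gives closed examples in every dimension. For question~(\ref{q2}) we need to measure both cycles and manifolds.

\begin{definition}
The \define{mass} $|c|$ of a singular, simplicial, or cubical chain $c$ is the sum of the absolute values of its coefficients. A \define{finite cover} of a connected oriented manifold need not be connected, and carries the lifted orientation. We measure it by its number of sheets.
\end{definition}

Throughout, $n\geq2$. We answer the two questions as follows.

\begin{theorem}\label{thm.hyperbolic}
Let $M_0$ be a closed connected oriented arithmetic hyperbolic $n$-manifold of simplest type. For every space $X$ and every $z\in H_n(X;\bZ)$, some positive multiple of $z$ is realized by a finite cover of $M_0$. In particular, every closed connected oriented $n$-manifold is dominated by a closed hyperbolic manifold.
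\end{theorem}

\begin{theorem}\label{thm.size}
For $M_0$ as above there are positive integers $k$ and $C$, depending only on $M_0$, with the following property. If $X$ is any space and $z\in H_n(X;\bZ)$ is represented by a singular cycle of mass $V\geq1$, then $kz$ is realized by a finite cover of $M_0$ with at most $CV(\log 2V)^n$ sheets.
\end{theorem}

Section~\ref{sec.corners} sets up manifolds with corners and recalls Gaifullin's construction, which realizes cycles by covers of a manifold glued from permutohedra. What is needed is then a map of non-zero degree from a hyperbolic manifold to that one manifold. In Section~\ref{sec.partial} we cut out a hyperbolic manifold $P$ with right-angled corners, and show that any compatible finite collection of covers of its faces extends to a finite cover of $P$. Section~\ref{sec.shelling} contains the main construction, which applies this extension property once for each simplex in a shelling, and proves Theorem~\ref{thm.hyperbolic}. In Section~\ref{sec.trees} we replace an arbitrary cycle by one of bounded local complexity and prove Theorem~\ref{thm.size}. Section~\ref{sec.other} discusses how far the statements can be improved.

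\begin{remark}
The conjecture of Kotschick and L\"oh is elementary for $n=2$ and follows from work of Brooks~\cite{Brooks} for $n=3$; see Liu and Sun~\cite{LS} for much stronger results in that dimension. The closest earlier work is Gaifullin's. He found a manifold in each dimension whose finite covers realize a multiple of every class~\cite{G08}, and he proved in~\cite{G13} that hyperbolic manifolds coming from compact right-angled polytopes have the same property. That settled the case $n=4$. There are no such polytopes for $n\geq5$ (see~\cite{PV}), and as far as we know the conjecture was open in all of those dimensions.

In the construction of~\cite{G08}, the multiple and the number of sheets depend on the links of the cycle, and the general bounds it provides are superexponential in $V$. We know of no earlier polynomial bound on the size of a realizing manifold that is uniform in $X$, even without a condition on the geometry. Slightly superlinear bounds for the related problem of filling a manifold or cycle of bounded geometry are proved in~\cite{CDMW,MW}.
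\end{remark}

\section{Manifolds with typed corners, including the permutohedron}\label{sec.corners}

The material of this section is known. We include the proof of Proposition~\ref{prop.gaifullin} because we need to count its sheets. Write $[n]=\{1,\dots,n\}$.

\begin{definition}
A \define{manifold with typed corners} is a compact oriented $n$-manifold $P$ with closed subsets $P_1,\dots,P_n$, such that $(P;P_1,\dots,P_n)$ is locally modeled on the orthant $[0,\infty)^n$ with its $n$ coordinate facets. For $I\subseteq[n]$ put $P_I=\bigcap_{i\in I}P_i$, with $P_\emptyset=P$. The components of $P_I$ are the \define{faces of type $I$}. They have dimension $n-|I|$.

The \define{double} of $P$ is the closed manifold
$$\D(P)=\bigl(P\times(\bZ/2)^n\bigr)\big/\bigl((p,g)\sim(p,g+e_i)\text{ for }p\in P_i\bigr),$$
where $e_1,\dots,e_n$ is the standard basis. We orient the copy $P\times\{g\}$ by $(-1)^{|g|}$ times the orientation of $P$, where $|g|$ is the number of non-zero coordinates of $g$.
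\end{definition}

A map $P\to P'$ carrying each $P_i$ into $P'_i$ induces a map $\D(P)\to\D(P')$. If $P$ and $P'$ are connected and each has a face of type $[n]$, then the doubles are connected, and the degree of this map equals that of $(P,\partial P)\to(P',\partial P')$.

\begin{example}\label{ex.perm}
Let $\Pi$ be the convex hull of the permutations of $(0,1,\dots,n)\in\bR^{n+1}$, translated so that its center is the origin. This is the \define{permutohedron}, a simple $n$-polytope in the hyperplane $\sum x_i=0$. It has one facet $\Pi(\omega)$ for each nonempty proper subset $\omega\subset\{0,\dots,n\}$, namely the set where $\sum_{i\in\omega}x_i$ is maximal. A collection of facets has a common point exactly when the subsets form a chain.

Let $L$ be the simplicial complex of such chains. It is the boundary complex of the simplicial polytope dual to $\Pi$. For $\eta\in L$ put $\Pi(\eta)=\bigcap_{\omega\in\eta}\Pi(\omega)$, with $\Pi(\emptyset)=\Pi$. We give both the vertex $\omega$ of $L$ and the facet $\Pi(\omega)$ the type $|\omega|\in[n]$. Each maximal simplex of $L$ has one vertex of each type, and $\Pi$ becomes a manifold with typed corners. Its double $\D(\Pi)$ is the Tomei manifold~\cite{Tomei}.

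Let $\Delta$ be the standard $n$-simplex, also translated to be centered at the origin, and let $\Delta(\omega)$ be its face with vertex set $\omega$. Extending over faces of increasing dimension, by convexity, gives a map $\pi:\Pi\to\Delta$ with $\pi(\Pi(\omega))\subseteq\Delta(\omega)$ for all $\omega$. The function $\sum_{i\in\omega}x_i$ is positive on both $\Pi(\omega)$ and $\Delta(\omega)$. So the straight-line homotopy from the inclusion of $\partial\Pi$ to $\pi|_{\partial\Pi}$ avoids the origin, and $\pi$ has degree one.
\end{example}

\begin{definition}
A finite $n$-dimensional simplicial complex is \define{colored} if its vertices carry colors $0,\dots,n$, distinct on each simplex. We orient its $n$-simplices by the order of their colors. A simplicial $n$-cycle has \define{load at most $d$} if, at each vertex, the absolute values of the coefficients of the $n$-simplices containing that vertex add up to at most $d$.
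\end{definition}

\begin{remark}\label{rem.colored}
The simplices of a singular $n$-cycle of mass $V$, together with their faces, form a finite $\Delta$-complex mapping to $X$. Its second barycentric subdivision is a simplicial complex, colored by the dimensions of the cells of the first subdivision. The homology class is therefore the image of a simplicial cycle of mass at most $((n+1)!)^2V$ in a colored complex.
\end{remark}

\begin{proposition}[Gaifullin~\cite{G08}]\label{prop.gaifullin}
For all $n$ and $d$ there is an integer $m_0(n,d)$ with the following property. Let $c\neq0$ be an $n$-cycle of load at most $d$ in a colored complex $K$. Then for some integer $m$ with $1\leq m\leq m_0(n,d)$, the class $2^{n-1}m[c]$ is realized by a cover of $\D(\Pi)$ with $m|c|/2$ sheets.
\end{proposition}

\begin{proof}
Write $c=\sum_{a\in S}\epsilon(a)\,a$, where $S$ is an indexing set with $|c|$ elements, $\epsilon(a)=\pm1$, and each $a$ is regarded as a color-preserving map $\Delta\to K$. Since $c$ is a cycle, each $(n-1)$-simplex lies in equally many positive and negative members of $S$. For each color $i$ we can thus choose a sign-reversing involution $s_i$ of $S$ such that $a$ and $s_ia$ share the face opposite color $i$.

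Let $G_\omega$ be the group of permutations of $S$ generated by the $s_i$ with $i\notin\omega$. Members of a $G_\omega$-orbit agree on $\Delta(\omega)$, so each orbit has at most $d$ elements. There are boundedly many isomorphism types of such orbits, regarded as sets with at most $n$ given involutions. Hence $|G_\omega|$ is bounded in terms of $n$ and $d$. Let $\cI_\omega\subseteq G_\omega$ be the nonempty set of sign-reversing involutions, and put $m=\prod_\omega|\cI_\omega|$. Define
$$\Omega=\Bigl\{(a,(u_\gamma),g)\in S\times\prod_\gamma\cI_\gamma\times(\bZ/2)^n : \epsilon(a)=(-1)^{|g|}\Bigr\}.$$
If $\gamma\subseteq\omega$ then $G_\omega\subseteq G_\gamma$. So we get an involution $\Phi_\omega$ of $\Omega$ by setting
$$\Phi_\omega(a,(u_\gamma),g)=(u_\omega a,(u'_\gamma),g+e_{|\omega|}),\qquad
u'_\gamma=\begin{cases}u_\omega u_\gamma u_\omega,&\gamma\subseteq\omega,\\ u_\gamma,&\text{otherwise.}\end{cases}$$
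For $\gamma\subsetneq\omega$ the involutions $\Phi_\gamma$ and $\Phi_\omega$ commute. Indeed, both composites send $a$ to $u_\omega u_\gamma a$. Both conjugate $u_\delta$ by $u_\omega u_\gamma$ if $\delta\subseteq\gamma$, conjugate it by $u_\omega$ if $\delta\subseteq\omega$ but $\delta\not\subseteq\gamma$, and fix it otherwise.

Let $T$ be the quotient of $\Pi\times\Omega$ by the relations $(p,b)\sim(p,\Phi_\omega b)$ for $p\in\Pi(\omega)$. At a point on exactly $l$ facets, the relevant involutions commute and change $l$ different coordinates of $g$. Projection to $g$ therefore defines a covering $T\to\D(\Pi)$, with $|\Omega|/2^n=m|c|/2$ sheets.

The formula $(p,(a,(u_\gamma),g))\mapsto a(\pi(p))$ respects the identifications and defines a map $T\to K$. Each copy of $\Pi$ maps onto its simplex $a$ with degree $(-1)^{|g|}=\epsilon(a)$, and each $a\in S$ occurs $2^{n-1}m$ times. Since $H_n(K)$ injects into $H_n(K,K^{(n-1)})$, the image of $[T]$ is $2^{n-1}m[c]$.
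\end{proof}

\section{Partial covers of a hyperbolic chamber}\label{sec.partial}

We use two published results in this section. The first is the local-to-global principle for quasigeodesics \cite[Chapitre~3]{CDP}, in the following form. There are constants $\rho,\kappa>0$ such that any path $\gamma$ in $\bH^n$ satisfying
\begin{equation}\label{eq.local}
\tfrac12|s-t|\leq d(\gamma(s),\gamma(t))\leq|s-t|\qquad\text{whenever }|s-t|\leq\rho
\end{equation}
satisfies $d(\gamma(s),\gamma(t))\geq|s-t|/\kappa$ for all $s$ and $t$. (The additive constant in the usual statement is absorbed by enlarging $\rho$ and $\kappa$.) The second is the theorem of Bergeron, Haglund, and Wise~\cite{BHW}: in a cocompact arithmetic lattice of simplest type, every quasiconvex subgroup is an intersection of subgroups of finite index.

Fix $M_0$ as in Theorem~\ref{thm.hyperbolic}, and put $R=2^{n+1}\rho$. Diagonalizing $q$ over $\bK$ does not change the commensurability class. So $\pi_1(M_0)$ is commensurable with a cocompact lattice $\Gamma_0$ containing the reflections $r_1,\dots,r_n$ in the coordinate hyperplanes $H_1,\dots,H_n$ of $\bH^n$. These hyperplanes meet orthogonally at a point $x_0$.

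Only finitely many conjugacy classes of $\Gamma_0$ contain an element moving some point by at most $4R$. Finitely generated linear groups are residually finite, so $\Gamma_0$ has an orientation-preserving normal subgroup $\Gamma$ of finite index whose non-trivial elements move every point by more than $4R$. A \define{mirror of type $i$} is a $\Gamma$-translate of $H_i$. By normality, the reflection in such a mirror lies in the coset $r_i\Gamma$.

\begin{lemma}\label{lem.mirrors}
Every mirror has a unique type. Two distinct mirrors at distance at most $R$ have different types and meet orthogonally.
\end{lemma}

\begin{proof}
For $i\neq j$ the element $r_ir_j$ has a fixed point, so it is not in $\Gamma$. This proves the first claim. Let $r$ and $r'$ be the reflections in distinct mirrors at distance at most $R$. Some point is fixed by $r$ and moved at most $2R$ by $r'$. It is then moved at most $2R$ by $rr'$ and at most $4R$ by $(rr')^2$. Thus $rr'\notin\Gamma$, so the types differ. Since the $r_i$ commute, $(rr')^2\in\Gamma$, and so $(rr')^2=1$. Distinct commuting reflections have orthogonal mirrors.
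\end{proof}

In particular, the mirrors form a locally finite family and cut $\bH^n$ into closed convex chambers. Let $\widetilde P$ be a chamber containing $x_0$, let $\Lambda$ be its stabilizer in $\Gamma$, and set
$$P=\widetilde P/\Lambda.$$
This quotient is compact, because $\Gamma$ is cocompact and the chambers form a locally finite $\Gamma$-invariant family. Let $P_i$ be the image of the set of points of $\widetilde P$ on mirrors of type $i$. Then $P$ is a connected hyperbolic manifold with typed corners, all of them right-angled, and $x_0$ gives a face of type $[n]$. The components of the preimages of faces of $P$ are the nonempty intersections of $\widetilde P$ with sets of mirrors. We call these convex sets the faces of $\widetilde P$. This construction is essentially that of the hyperbolizing pieces of Charney and Davis~\cite{CD}.

\begin{lemma}\label{lem.double}
If $P'$ is a connected finite cover of $P$, then $\D(P')$ is a connected finite cover of $\bH^n/\Gamma$.
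\end{lemma}

\begin{proof}
The reflections $r_i$ generate an isometric action of $(\bZ/2)^n$ on $\bH^n/\Gamma$, in which $e_i$ acts as the reflection across the image of every mirror of type $i$. Let $\bar p$ be the image of $p\in P'$ in $\bH^n/\Gamma$. Then $(p,g)\mapsto g\bar p$ is well defined on $\D(P')$. It is a local isometry of closed manifolds, hence a covering.
\end{proof}

\begin{definition}\label{def.partial}
A \define{partial cover} is a compact Hausdorff space $Y$ with a locally injective continuous map $Y\to P$, such that $Y$ is a finite union of closed subspaces, called \define{pieces}, each of which is a connected finite cover of some face of $P$. We write $Y_i$ and $Y_I$ for the preimages of $P_i$ and $P_I$. A component of $Y_I$ is \define{complete} if it is a cover of a face of type $I$.
\end{definition}

Locally, a partial cover is homeomorphic to a union of faces of an orthant. Every component of $Y_I$ is again a partial cover, since the intersection of a face of $P$ with $P_I$ is a union of faces.

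The next proposition follows the pattern of a combination theorem (compare~\cite{BC}) followed by Scott's criterion for separability~\cite{Scott}. Because the mirrors are so far apart, it needs no hypothesis on $Y$.

\begin{proposition}\label{prop.embed}
Every connected partial cover $Y$ embeds, over $P$, in a finite cover of $P$.
\end{proposition}

\begin{proof}
Let $\widetilde Y$ be the universal cover of $Y$, and let $\iota:\widetilde Y\to\widetilde P$ be a lift of $Y\to P$. Measuring paths by the lengths of their images makes $\widetilde Y$ a proper geodesic space. By a piece of $\widetilde Y$ we mean a component of the preimage of a piece of $Y$. It covers a face of $\widetilde P$, which is convex, and so $\iota$ maps it isometrically onto that face. Since $\iota$ is locally injective, a path in $\widetilde P$ has at most one lift with a given initial point. We claim that
\begin{equation}\label{eq.claim}
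d(y,y')\leq 2\,d(\iota y,\iota y')\qquad\text{whenever }d(y,y')\leq\rho.
\end{equation}

We first find an open ball $B\supseteq B(\iota y,2\rho)$, centered at a point $p\in\widetilde P$, such that every mirror meeting $B$ contains $p$. Begin with $p=\iota y$ and radius $r=2\rho$. If some mirror meets $B(p,r)$ and misses $p$, let $H$ be a nearest such mirror. Replace $p$ by its orthogonal projection $p'$ to $H$, and replace $r$ by $2r$. As long as $r\leq R$, the mirrors through $p$ are orthogonal to $H$ by Lemma~\ref{lem.mirrors}, so they contain the segment $[p,p']$. No other mirror meets this segment before $p'$. Thus $p'\in\widetilde P$, and $p'$ lies on more mirrors than $p$. A point lies on at most $n$ mirrors, so the process stops after at most $n$ steps, with $r\leq2^{n+1}\rho=R$ throughout.

Every face of $\widetilde P$ meeting $B$ now contains $p$. Given $w\in\iota^{-1}(B)$, lift the segment from $\iota w$ to $p$ inside a piece containing $w$. By uniqueness of lifts, the endpoint $e(w)$ does not depend on the piece. The function $e$ is constant on the part of each piece lying over $B$. These parts form a locally finite closed cover of $\iota^{-1}(B)$, so $e$ is locally constant. A geodesic from $y$ to $y'$ lies over $B$, and therefore $e(y)=e(y')$.

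Choose pieces containing $y$ and $y'$, with images $E$ and $E'$. They share the point $e(y)$, so by uniqueness of lifts they agree over the convex set $E\cap E'$. Let $b$ be the orthogonal projection of $\iota y$ to the totally geodesic subspace spanned by $E'$. This projection is a composite of projections to mirrors through $p$. Each of those maps $B$ into itself, and maps every mirror through $p$, and each of its closed half-spaces, into itself. It follows that $b\in E\cap E'$. Both $d(\iota y,b)$ and $d(b,\iota y')$ are at most $d(\iota y,\iota y')$. The two segments $[\iota y,b]$ and $[b,\iota y']$ lift to a path from $y$ to $y'$, which proves~\eqref{eq.claim}.

By~\eqref{eq.claim}, the image of every geodesic of $\widetilde Y$ satisfies~\eqref{eq.local}. Hence $\iota$ is a bi-Lipschitz embedding. Consequently $\pi_1(Y)$ maps isomorphically onto a subgroup $\Theta\subseteq\Lambda$ that is quasiconvex in $\Gamma$, and $Y$ embeds in $\widetilde P/\Theta$.

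Choose a compact set $A\subseteq\iota(\widetilde Y)$ mapping onto $Y$. Only finitely many $g\in\Lambda\smallsetminus\Theta$ satisfy $gA\cap A\neq\emptyset$. By~\cite{BHW}, some finite-index subgroup $\Lambda'\subseteq\Lambda$ contains $\Theta$ and none of these elements. Then $Y$ embeds in $\widetilde P/\Lambda'$.
\end{proof}

\begin{corollary}\label{cor.complete}
Let $Y$ be a partial cover and let $Z$ be a component of $Y_I$. Then $Z$ embeds over $P$ in a connected finite cover $Z'$ of a face of type $I$. The space $Y'=Y\cup_ZZ'$ is a partial cover, and $Z'$ is a complete component of $Y'_I$.
\end{corollary}

\begin{proof}
Embed $Z$ in a finite cover $P'$ of $P$, and let $Z'$ be the component of $P'_I$ containing it. Only the local injectivity of $Y'\to P$ at a point $z\in Z$ needs checking. Choose neighborhoods $U$ of $z$ in $Y$ and $U'$ of $z$ in $Z'$, each mapping injectively to $P$, with $U\cap Y_I\subseteq Z\cap U'$. Suppose $u\in U$ and $u'\in U'$ have the same image. This image lies in $P_I$, so $u\in U\cap Y_I\subseteq U'$, and hence $u=u'$.
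\end{proof}

\section{A shelling argument and a proof of Theorem \texorpdfstring{\ref{thm.hyperbolic}}{1}}\label{sec.shelling}

We want a map of degree $\pm1$ from a finite cover of $P$ to $\Pi$. Such a map will be specified by saying which facet of $\Pi$ receives each facet of the cover. Recall the complex $L$ from Example~\ref{ex.perm}.

\begin{definition}
A \define{labeling} of a partial cover $Y$ consists of locally constant functions
$$\lambda_i:Y_i\to\{\text{vertices of $L$ of type }i\},\qquad i\in[n],$$
such that for every $y\in Y$ the set $\lambda(y)=\{\lambda_i(y):y\in Y_i\}$ is a simplex of $L$, possibly empty. The \define{label} of a component $Z$ of $Y_I$ is the simplex $\{\lambda_i(Z):i\in I\}$.
\end{definition}

\begin{lemma}\label{lem.degree}
Let $P'$ be a labeled connected finite cover of $P$. Suppose that for some maximal simplex $\sigma$ of $L$ there is exactly one point $y\in P'$ with $\lambda(y)=\sigma$. Then there is a map $\D(P')\to\D(\Pi)$ of degree $\pm1$.
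\end{lemma}

\begin{proof}
We define $f:P'\to\Pi$ over faces of increasing dimension, so that a face with label $\eta$ goes into $\Pi(\eta)$. The boundary of such a face consists of faces whose labels contain $\eta$. It has therefore already been mapped into the convex set $\Pi(\eta)$, and the map extends.

For $0\leq l\leq n$, let $\eta_l$ consist of the vertices of $\sigma$ of types $1,\dots,l$, and put $W_l=\{y:\eta_l\subseteq\lambda(y)\}$. This is a union of faces of type $\{1,\dots,l\}$. We orient $W_{l+1}\subseteq\partial W_l$ and $\Pi(\eta_{l+1})\subseteq\partial\Pi(\eta_l)$ as boundaries. Let $d_l$ be the degree of
$$f:(W_l,\partial W_l)\to(\Pi(\eta_l),\partial\Pi(\eta_l)).$$
The map $f$ sends $W_{l+1}$ to the facet $\Pi(\eta_{l+1})$ of $\Pi(\eta_l)$, and sends the closure of the rest of $\partial W_l$ to the union of the other facets. By excision and the naturality of the boundary homomorphism, $d_l=d_{l+1}$. Since $W_n$ is one point, $d_0=\pm1$. Finally, $f$ respects types, so it induces a map of doubles of the same degree.
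\end{proof}

There is always a labeling that uses the vertices of a single maximal simplex, but its degree is zero. The construction below starts from one point with the desired label. It then completes faces so as to shrink the part of $L$ that is still in use, until a single simplex remains and the trivial labeling finishes the job.

\begin{proposition}\label{prop.main}
Some connected finite cover $P'$ of $P$ has a labeling satisfying the hypothesis of Lemma~\ref{lem.degree}.
\end{proposition}

\begin{proof}
The boundary complex of a simplicial polytope is shellable~\cite{BM}. For $L$, this means that its maximal simplices can be ordered $\sigma_1,\dots,\sigma_N$ with the following property. Let $L_t$ be the subcomplex generated by $\sigma_1,\dots,\sigma_t$, where $L_0$ contains no simplices, not even the empty one. Then for each $t$ there is a face $\tau_t\subseteq\sigma_t$ with
\begin{equation}\label{eq.shelling}
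L_t\smallsetminus L_{t-1}=\{\eta:\tau_t\subseteq\eta\subseteq\sigma_t\}.
\end{equation}
Since $\tau_t\notin L_{t-1}$, every simplex of $L_t$ containing $\tau_t$ is a face of $\sigma_t$. Since $L$ is a sphere, every proper face of $\sigma_N$ lies in another maximal simplex, and so $L_{N-1}=L\smallsetminus\{\sigma_N\}$.

For $t=N-1,N-2,\dots,0$ we construct a labeled connected partial cover $Y$ such that:
\begin{enumerate}
\item[(a)] for every $I\subseteq[n]$, each component of $Y_I$ whose label is not in $L_t$ is complete;
\item[(b)] exactly one point $y\in Y$ has $\lambda(y)=\sigma_N$.
\end{enumerate}
For $t=N-1$, let $Y$ be a single face of $P$ of type $[n]$, labeled by $\sigma_N$. For $t=0$, condition~(a) with $I=\emptyset$ says that $Y$ is a cover of $P$, and so the proposition follows.

Suppose that $Y$ has been constructed for some $t\geq1$. Write $\tau=\tau_t$ and $\sigma=\sigma_t$, let $v_j$ be the vertex of $\sigma$ of type $j$, and let $I$ be the set of types occurring in $\tau$. The components of $Y_I$ with label $\tau$ are disjoint and finite in number. Apply Corollary~\ref{cor.complete} to each of them in turn, attaching a cover $Z'$ along each such component $Z$. The result is a connected partial cover $Y'\supseteq Y$.

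We extend the labeling over each $Z'$. For $i\in I$ put $\lambda_i=v_i$ on $Z'$. Now let $j\notin I$. Consider a component $F$ of $Z\cap Y_j$ on which $\lambda_j$ takes a value $v\neq v_j$. It is a component of $Y_{I\cup\{j\}}$ with label $\tau\cup\{v\}$. This simplex contains $\tau$ and is not a face of $\sigma$, so it is not in $L_t$. By~(a), $F$ is complete. A cover of a face of type $I\cup\{j\}$ that embeds in $Z'_j$ is a union of components of $Z'_j$. So $F$ is an entire component of $Z'_j$. We may therefore keep the old values of $\lambda_j$ on all such $F$, and put $\lambda_j=v_j$ on the rest of $Z'_j$. This function is locally constant and agrees with the old one on $Z\cap Y_j$.

By construction,
\begin{equation}\label{eq.new}
\lambda(y)\subseteq\sigma\qquad\text{for every }y\in Y'\smallsetminus Y.
\end{equation}
The old points keep their labels. Thus we have a labeling of $Y'$, and (b) persists because $\sigma\neq\sigma_N$.

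To check~(a) for $t-1$, let $F$ be a component of $Y'_J$ with label $\eta\notin L_{t-1}$. If $\eta\notin L_t$, then $\eta\not\subseteq\sigma$, so $F\subseteq Y$ by~\eqref{eq.new}. Then $F$ is a component of $Y_J$, and was already complete. If $\eta\in L_t$, then $\tau\subseteq\eta$ by~\eqref{eq.shelling}. In this case $F$ lies in a component of $Y'_I$ with label $\tau$, that is, in one of the $Z'$. So $F$ is a component of $Z'_J$, and it is complete because $Z'$ is a cover of a face of type $I\subseteq J$.
\end{proof}

\begin{corollary}\label{cor.transfer}
There are positive integers $b$ and $e$, depending only on $M_0$, with the following property. If a class $z$ is realized by a cover of $\D(\Pi)$ with $s$ sheets, then $ez$ is realized by a cover of $M_0$ with $bs$ sheets.
\end{corollary}

\begin{proof}
Take $P'$ from Proposition~\ref{prop.main}. By Lemma~\ref{lem.double}, $\D(P')$ and $M_0$ have a common connected finite cover $M_1$. Let $b$ be its number of sheets over $M_0$. By Lemma~\ref{lem.degree} there is a map $h:M_1\to\D(\Pi)$ of non-zero degree $e$. Composing with the orientation-reversing involution $e_1$ of $\D(\Pi)$ if necessary, we may assume that $e>0$.

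Let $T\to\D(\Pi)$ be a cover with $s$ sheets. Its pullback $h^*T$ is a cover of $M_1$ with $s$ sheets. By naturality of the transfer, the projection $h^*T\to T$ sends $[h^*T]$ to $e[T]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.hyperbolic}]
We take $X$ to be nonempty, so that the zero class is realized by a constant map. If $z\neq0$, then Remark~\ref{rem.colored} and Proposition~\ref{prop.gaifullin} show that a positive multiple of $z$ is realized by a finite cover of $\D(\Pi)$. Corollary~\ref{cor.transfer} gives the first assertion.

For the second, let $z$ be the fundamental class of a closed connected oriented manifold. The degrees on the components of the resulting cover have a positive sum, so one of them is non-zero.
\end{proof}

\section{Two uses of a binary tree and a proof of Theorem \texorpdfstring{\ref{thm.size}}{2}}\label{sec.trees}

The proof of Proposition~\ref{prop.main} gives no useful bound on the size of $P'$, but it is used only once for each $M_0$. All dependence on the cycle enters through its load in Proposition~\ref{prop.gaifullin}. We now show that the load can be bounded in terms of $n$ at little cost in mass.

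Let $\cT$ be the infinite rooted binary tree, with root $o$ and edges of length one. For $v\in\cT$, let $|v|$ be the distance from $o$ to $v$. If $v\neq o$ is a vertex, let $v^-$ be its parent. We regard paths $[v,w]$ as oriented $1$-chains, and powers of $\cT$ as cube complexes. The first lemma spreads out large links. It is a chain-level analogue of Bentley's range trees~\cite{Bentley}. Freedman and Hastings~\cite{FH} obtain a related polylogarithmic decongestion for cycles in graphs by another method.

\begin{lemma}\label{lem.spread}
Let $c\neq0$ be an $n$-cycle in a colored complex $K$, and put $h=\lceil\log_2(2|c|)\rceil$. There are a finite subcomplex $Q\subset\cT^{n+1}$, a cubical $n$-cycle $c'$ in $Q$, and a map $f:Q\to K$, such that $f_*[c']=[c]$ and $|c'|\leq(n+1)h^n|c|$.
\end{lemma}

\begin{proof}
We may assume that $K$ is the support of $c=\sum_\sigma c_\sigma\sigma$. It then has at most $|c|$ vertices of each color. For each color, identify these vertices with distinct vertices of $\cT$ of depth $h$. An $n$-simplex $\sigma=(v_0,\dots,v_n)$ determines a box
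$$Q_\sigma=[o,v_0]\times\dots\times[o,v_n].$$
Call a facet of this box \define{inner} if one coordinate is fixed at $o$, and \define{outer} if the $i$th coordinate is fixed at $v_i$ for some $i$. Let $Q$ be the union of the outer facets of all the boxes, and put
$$c'=\partial\sum_\sigma c_\sigma Q_\sigma.$$
The $i$th inner facet of $Q_\sigma$ depends only on the face of $\sigma$ opposite color $i$. Since $c$ is a cycle, the inner facets cancel. Thus $c'$ is a cycle in $Q$. Each box has $n+1$ outer facets, each made of $h^n$ cubes, which gives the bound on the mass.

For $p\in\cT$ put $t(p)=\max(0,|p|-h+1)$. On the outer facets of $Q_\sigma$ define, in barycentric coordinates,
$$f(p_0,\dots,p_n)=\frac{\sum_it(p_i)\,v_i}{\sum_it(p_i)}\in\sigma.$$
The denominator is at least $1$. If $t(p_i)>0$, then $p_i$ determines $v_i$. So the formulas for different boxes agree and define a continuous map $f:Q\to K$.

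The preimage of the interior of $\sigma$ lies in the $n+1$ outer $n$-cubes at the corner $(v_0,\dots,v_n)$ of $Q_\sigma$, and these cubes belong to no other box. In the coordinates $t_i=t(p_i)$ this preimage is $\{t\in(0,1]^{n+1}:\max_it_i=1\}$. There $f$ is radial projection, a homeomorphism onto the open simplex. So the coefficient of $\sigma$ in $f_*[c']$ is $\pm c_\sigma$, with a sign independent of $\sigma$. Replace $c'$ by $-c'$ if necessary.
\end{proof}

The complex $Q$ has bounded local complexity, but $c'$ may have large coefficients. We remove them by expanding in base two and sending the carries along the edges of a further tree.

\begin{lemma}\label{lem.binary}
Let $c$ be a cubical $n$-cycle in a subcomplex $Q\subset\cT^{n+1}$. There is a cubical $n$-cycle $\hat c$ in $\cT\times Q$ that projects to $c$, has coefficients of absolute value at most $6$, and satisfies $|\hat c|\leq(24n+2)|c|$.
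\end{lemma}

\begin{proof}
Let $c_j$ be obtained from $c/2^j$ by rounding each coefficient toward zero, and put $a_j=c_j-2c_{j+1}$. Then $c_j=0$ for large $j$, the coefficients of $a_j$ lie in $\{-1,0,1\}$, and $c=\sum_j2^ja_j$. An $(n-1)$-cube of $\cT^{n+1}$ is a face of at most six $n$-cubes. Since $\partial c_j=\partial(c_j-c/2^j)$, the coefficients of $\partial c_j$ have absolute value at most $6$.

Summing over the vertices of $\cT$, define
$$\hat c=\sum_v v\times a_{|v|}\;-\;\sum_{v\neq o}[v^-,v]\times\partial c_{|v|}.$$
Over a vertex of depth $j$, the boundary of each of the two sums is $\partial c_j-2\partial c_{j+1}$. At the root this uses $\partial c_0=0$. Hence $\hat c$ is a cycle, and its coefficients are bounded as claimed. Projection to $Q$ kills the second sum and sends the first to $\sum_j2^ja_j=c$.

Let $\nu_j$ be the number of cubes whose coefficient in $c$ has absolute value at least $2^j$. Both $c_j$ and $a_j$ are supported on these cubes, each of which has $2n$ facets. So $|a_j|\leq\nu_j$ and $|\partial c_j|\leq12n\nu_j$. Finally,
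$$|\hat c|\leq(12n+1)\sum_j2^j\nu_j\leq(24n+2)|c|,$$
because a cube with coefficient $w$ contributes $\sum_{2^j\leq|w|}2^j\leq2|w|$ to the middle sum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.size}]
We may assume that $z\neq0$. Apply Remark~\ref{rem.colored}, Lemma~\ref{lem.spread}, and Lemma~\ref{lem.binary} in succession. They exhibit $z$ as the image of a cubical cycle $\hat c$ in $\cT^{n+2}$, under a map defined on its support. The coefficients of $\hat c$ have absolute value at most $6$, and its mass is at most $V(\log2V)^n$ times a constant depending only on $n$.

Barycentrically subdivide the support of $\hat c$, and color each vertex by the dimension of the cube it comes from. The number of cubes meeting a given cube of $\cT^{n+2}$ is bounded in terms of $n$. So the subdivided cycle $c$ has load at most some $d=d(n)$, and
$$|c|=2^nn!\,|\hat c|\leq C_1(n)\,V(\log2V)^n.$$

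Put $m_0=m_0(n,d)$. By Proposition~\ref{prop.gaifullin}, for some $m\leq m_0$ the class $2^{n-1}mz$ is realized by a cover of $\D(\Pi)$ with $m|c|/2$ sheets. The disjoint union of $m_0!/m$ copies of this cover realizes $2^{n-1}m_0!\,z$ and has $m_0!\,|c|/2$ sheets. By Corollary~\ref{cor.transfer}, the theorem holds with $k=2^{n-1}m_0!\,e$ and any integer $C\geq b\,m_0!\,C_1(n)/2$.
\end{proof}

\section{Limits of the two theorems}\label{sec.other}

One might hope to take $k=1$ when $z$ is the fundamental class of a smooth manifold, since Thom's obstructions then vanish. Constant curvature brings obstructions of its own.

\begin{example}
Let $M$ be a closed oriented hyperbolic $8$-manifold, let $f:M\to\mathbb{CP}^4$ be a map, and let $y\in H^2(M;\bZ)$ be the pullback of a generator. Modulo $3$, the Steenrod power $\mathcal P^1:H^4(M)\to H^8(M)$ is, up to sign, multiplication by $p_1(M)$~\cite{Hirzebruch}. The Pontryagin forms of a metric of constant curvature vanish, so $p_1(M)$ is torsion and $p_1(M)\,y^2=0$. On the other hand, $\mathcal P^1(y^2)=2y^4$. Thus $3$ divides the degree of $f$.
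\end{example}

The exponent of $V$ in Theorem~\ref{thm.size} cannot be lowered. Let $X$ be a connected cover of $M_0$ with $j$ sheets; there are such covers with $j$ arbitrarily large. Lifting a triangulation represents $[X]$ by a cycle of mass $O(j)$. Simplicial volume is positive for $M_0$ and multiplicative under covers, and a map of degree $k$ forces the simplicial volume of its source to be at least $k$ times that of its target~\cite{Gromov}. So a cover of $M_0$ realizing $k[X]$ has at least $kj$ sheets. We do not know whether the logarithmic factor can be removed.

Finally, arithmeticity was used only in Section~\ref{sec.partial}, and only for two properties: the lattice is commensurable with one containing $n$ reflections in mutually orthogonal hyperplanes, and its quasiconvex subgroups are separable. Both theorems hold for any closed oriented hyperbolic manifold with these properties. Our argument does not decide whether they hold for every closed oriented hyperbolic manifold $M_0$.

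\end{document}
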